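\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Self-shrinkers of low entropy and large dimension]{A self-shrinker of low entropy and large dimension is a cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for $n$ large, a self-shrinker in $\R^{n+1}$ with entropy at most $\lambda(\Sp^{\lfloor n/2\rfloor})$ is a hyperplane or a round cylinder $\Sp^k\times\R^{n-k}$. The classification holds up to any level asymptotically below the density of the Simons cones. It follows that, in these dimensions, the mean curvature flow of a closed connected hypersurface with entropy at most $\lambda(\Sp^{n-1}\times\R)$ is smooth until it disappears in a round point.
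\end{abstract}
\maketitle

\section{Introduction}
Hypersurfaces $M_t\subset\R^{n+1}$ move by mean curvature flow when their normal velocity is their mean curvature vector. By Huisken's monotonicity formula \cite{H}, the singularities of such a flow are modeled on \emph{self-shrinkers}, that is, on solutions $\Sigma$ of
\begin{equation}\label{SS}
H=\tfrac12\, x\cdot\nu .
\end{equation}
Here $\nu$ is the unit normal and $H=\Div_\Sigma\nu$. The simplest solutions are the hyperplanes through the origin and the \emph{round cylinders}, by which we mean the rotations of $\sqrt{2k}\,\Sp^k\times\R^{n-k}$, $1\le k\le n$. The entropy $\lambda$ of Colding--Minicozzi \cite{CM} (see \eqref{Ent} below) does not increase along the flow. Thus, to understand flows of low entropy, one needs to know the self-shrinkers of low entropy. The round cylinders have entropy $\Lambda_k=\lambda(\Sp^k)$, and $\Lambda_k$ decreases to $\sqrt2$.

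When $n=2$, Bernstein and L. Wang \cite{BW2} showed that the plane, the sphere and the cylinder are the only self-shrinkers with $\lambda\le\Lambda_1$. Hence, a closed connected surface with $\lambda\le\Lambda_1$ disappears at its first singularity. Their proof rests on Brendle's classification in genus zero \cite{Br2}. Bernstein and S. Wang \cite{BSW} pointed out that no such classification was known when $n\ge3$. Working without it, they proved that the level set flow of a closed connected hypersurface in $\R^4$ with $\lambda\le\Lambda_2$ stays connected. The sharp entropy bound for closed hypersurfaces \cite{BW1,Z} and the low entropy Schoenflies theorem \cite{BW4,CCMS} were also obtained by working around the unknown singularity models. About the models themselves, it is known that the sphere has the least entropy among closed self-shrinkers \cite{CIMW}, that the round cylinders are isolated \cite{CIM}, and that low entropy restricts the topology \cite{BW3,HW}. Recently, the least density of a non-flat regular minimal cone was determined in \cite{OAI}.

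In this paper we prove the classification in all sufficiently large dimensions.

\begin{thm}\label{main}
Given $\epsilon>0$, there is an $n_0=n_0(\epsilon)$ with the following property. If $n\ge n_0$ and $\Sigma\subset\R^{n+1}$ is a smooth, properly embedded self-shrinker with
\begin{equation}\label{Bound}
\lambda(\Sigma)\le\sqrt2\Big(1+\frac{1-\epsilon}{4n}\Big),
\end{equation}
then $\Sigma$ is a hyperplane or a round cylinder.
\end{thm}

Nothing is assumed about the curvature, topology or ends of $\Sigma$. As $\Lambda_k=\sqrt2(1+\frac1{12k}+O(k^{-2}))$, the theorem applies when $\lambda(\Sigma)\le\Lambda_k$ and $k\ge\alpha n$, for any fixed $\alpha>\frac13$ and $n$ large. So it identifies roughly the first $2n/3$ entropy levels. It also extends to singular self-shrinkers.

\begin{cor}\label{weak}
For $n\ge n_0(\epsilon)$, every non-zero integral $n$-varifold in $\R^{n+1}$ that satisfies \eqref{SS} weakly and obeys \eqref{Bound} is a hyperplane or a round cylinder of multiplicity one. In particular, these are the only singularity models of an integral Brakke flow whose initial entropy obeys \eqref{Bound}.
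\end{cor}

\begin{cor}\label{flow}
For $n$ sufficiently large, let $M\subset\R^{n+1}$ be a closed, connected hypersurface with $\lambda(M)\le\lambda(\Sp^{n-1}\times\R)$. Then the mean curvature flow of $M$ is smooth until it disappears in a round point. In particular, its level set flow neither fattens nor disconnects.
\end{cor}

In contrast with \cite{CCMS}, the initial hypersurface is not perturbed. The corollaries use the main theorem of the preprint \cite{OAI}. Theorem \ref{main} does not.

\begin{rem}
The constant $\frac14$ in Corollary \ref{weak} is sharp, as the cone over $\Sp^k\times\Sp^k$, $n=2k+1$, has entropy $\Lambda_k^2/\Lambda_{2k}=\sqrt2(1+\frac1{4n}+O(n^{-2}))$. Our proof is by contradiction and gives no value for $n_0$. The classification in $\R^4$ remains open.
\end{rem}

We consider self-shrinkers of growing dimension whose entropy tends to $\sqrt2$. No compactness theorem applies to such a sequence, so the estimates must be independent of the dimension. We first show that $|A|^2\to\frac12$ in Gaussian measure (Theorem \ref{measure}). To do so, we deform $\Sigma\times\R$ into a family of graphs, one of which must have weighted area at least $\sqrt2$. This limits how unstable $\Sigma$ can be, while a two-point maximum principle limits how stable it can be. Next, an expansion of the entropy to order $1/n$ shows that $H$ has size $\sqrt n$. Finally, we show that $\int|\nabla A|^2$ is bounded by the measure of the region of high curvature, and that this measure is bounded by a higher power of $\int|\nabla A|^2$. Hence, both vanish.

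Two of our tools appear, for minimal hypersurfaces of spheres, in \cite{OAI}. These are the Lorentz boosts of the graph of the signed distance (Lemma \ref{boost}) and the inequality for the two-sided ball curvature (Lemma \ref{logK}). The latter descends from \cite{And,Br1}; see also the work of Nifa discussed in \cite{OAI}. Proposition \ref{reg} and Lemma \ref{flat} are dimension-free forms of results of White \cite{Wh} and Allard \cite{All}. The final step combines Huisken's comparison of $|A|$ with $H$ \cite{H} and a measure theoretic analog of the iteration in \cite{CIM}.

\section{Notation and Background}
Let $\rho(y)=(4\pi)^{-n/2}e^{-|y|^2/4}$ for $y\in\R^{n+1}$. The Gaussian area and the entropy of a hypersurface are
\begin{equation}\label{Ent}
F(\Sigma)=\int_\Sigma\rho\,d\cH^n\quad\text{and}\quad\lambda(\Sigma)=\sup_{r>0,\,y\in\R^{n+1}}F(r\Sigma+y).
\end{equation}
For real $N>0$, set $\Lambda_N=2\sqrt\pi\,(N/2e)^{N/2}/\Gamma(\frac{N+1}2)$. This agrees with $\lambda(\Sp^N)$ for integers $N$. It is strictly decreasing, because $(\log\Gamma)'(x+\frac12)>\log x$, and Stirling's formula gives
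\begin{equation}\label{Stir}
\log\Lambda_N=\log\sqrt2+\tfrac1{12N}+O(N^{-3}).
\end{equation}

Until the end of Section \ref{S:main}, $\Sigma$ is a smooth, properly embedded self-shrinker, not a hyperplane, with $\lambda(\Sigma)\le\frac32$. By \cite{CM}, $\lambda(\Sigma)=F(\Sigma)$. Each component has $F\ge1$, so $\Sigma$ is connected. It bounds a domain $\Omega$, and $\nu$ is the outward normal. Let $m=\rho\,\cH^n|_\Sigma$. Integrals with no measure indicated are taken with respect to $m$. \emph{The constants $c,C>0$ never depend on $n$.}

We write $D$ for the ambient derivative and $\nabla$ for the intrinsic one. The second fundamental form $A=\nabla\nu$ has eigenvalues $\kappa_i$, and we set
\[
V=|A|^2,\qquad w=V-\tfrac12,\qquad \cL=\Delta_\Sigma-\tfrac12x\cdot\nabla .
\]
For any unit vector $e$ one has, see \cite{CM},
\begin{equation}\label{Id}
\begin{gathered}
\cL(x\cdot e)=-\tfrac12x\cdot e,\qquad \cL H=-wH,\qquad \cL A=-wA,\\
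2\nabla H=Ax^\top,\qquad \int|x|^2=2nF(\Sigma).
\end{gathered}
\end{equation}
The first identity shows that $\int x\cdot e=0$, so $x\cdot e$ takes both signs on $\Sigma$. Testing it with a truncation of $x\cdot e$ gives
\begin{equation}\label{Cacc}
\int_{\{|x\cdot e|\le r\}}\big(1-(\nu\cdot e)^2\big)\le Cr .
\end{equation}
We use the Poincar\'e inequality of Brendle--Tsiamis \cite{BT} and the logarithmic Sobolev inequality of Brendle \cite{Br3}. They state that, for $u\in H^1(m)$ with mean $\bar u$,
\begin{equation}\label{Poin}
\int(u-\bar u)^2\le4\int|\nabla u|^2\quad\text{and}\quad\int u^2\log\frac{u^2}{\int u^2}\le4\int|\nabla u|^2 .
\end{equation}
The second is stated in \cite{Br3} for closed submanifolds, with an error term that vanishes where \eqref{SS} holds. It applies here because each compact piece of $\Sigma$ lies in a closed hypersurface. By Jensen's inequality, it implies
\begin{equation}\label{Small}
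\int_Su^2\le\frac{C\|u\|^2_{H^1}}{\log(1/m(S))}\quad\text{when }m(S)<1.
\end{equation}

Let $M_t=\sqrt{1-t}\,\Sigma$, and let $\Box=\partial_t-\Delta_{M_t}$ be the heat operator of this flow. Set $\rho_{x,t}(y,s)=(4\pi(t-s))^{-n/2}e^{-|y-x|^2/4(t-s)}$. The weighted monotonicity formula \cite{H,EH} says that $\frac d{ds}\int_{M_s}f\rho_{x,t}\,d\cH^n\le\int_{M_s}(\Box f)\rho_{x,t}\,d\cH^n$ for $f\ge0$. For $\sigma\in(0,1]$, $x\in\R^{n+1}$ and a function $f$ on $\Sigma$, define
\[
T_\sigma f(x)=\int_\Sigma k_\sigma(x,y)f(y)\,d\cH^n(y),\qquad k_\sigma(x,y)=\rho_{\sqrt{1-\sigma}\,x,\,\sigma}(y,0).
\]
Completing the square and using the entropy bound gives
\begin{equation}\label{Tail}
\int_\Sigma e^{\xi\cdot(y-\sqrt{1-\sigma}x)/\sqrt\sigma}\,k_\sigma(x,y)\,d\cH^n(y)\le\tfrac32e^{|\xi|^2}\quad\text{for all }\xi\in\R^{n+1}.
\end{equation}
In particular, taking $\sigma=1$, each $x\cdot e$ has Gaussian tails under $m$.

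\begin{lem}\label{T}
The operators $T_\sigma$ have the following properties.
\begin{enumerate}
\item $T_\sigma$ is symmetric on $L^2(m)$, $T_\sigma1\le\frac32$ on $\R^{n+1}$ and $T_\sigma1\ge1$ on $\Sigma$.
\item $\|D^jT_\sigma f\|\le C\sigma^{-j/2}\sup|f|$ for $j=1,2$, in the operator norm.
\item For $\sigma<1$ there is an $\alpha=\alpha(\sigma)>0$ so that $\|T_\sigma f\|_{L^{2+\alpha}(m)}\le C_\sigma\|f\|_{L^2(m)}$.
\item If $\sigma=1-e^{-\tau}$ and $G=T_\sigma f$, then, for every unit vector $\omega$,
\begin{gather*}
\partial_\tau G=\Delta_{\R^{n+1}}G-D^2G(\omega,\omega)-\tfrac12x\cdot DG+W,\\
W=\frac{1-\sigma}{4\sigma^2}\int_\Sigma\big((y-\sqrt{1-\sigma}\,x)\cdot\omega\big)^2k_\sigma f\,d\cH^n .
\end{gather*}
On $\Sigma$, with $\omega=\nu$, this reads $\partial_\tau G=\cL G+W$.
\end{enumerate}
\end{lem}
\begin{proof}
Item (1) follows from the symmetry of $\rho(x)k_\sigma(x,y)$, the entropy bound and the monotonicity formula. Item (2) follows from \eqref{Tail}, and Item (4) by differentiating $k_\sigma$. For Item (3), note that $(4\pi\sigma)^{-1/2}k_\sigma$ is the kernel of the Ornstein--Uhlenbeck semigroup $P_\sigma$ of $\R^{n+1}$. If $(1-\sigma')^3=1-\sigma$, then $T_\sigma=C_\sigma T_{\sigma'}^*P_{\sigma'}T_{\sigma'}$. Here $T_{\sigma'}:L^q(m)\to L^q(\rho\,dy)$ is bounded for $q=1,\infty$, and so for all $q$. Nelson's hypercontractivity theorem \cite{N}, applied to $P_{\sigma'}$, gives the claim.
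\end{proof}

\section{Curvature estimates independent of the dimension}
The two-sided ball curvature of $\Sigma$ is
\[
\mu(x)=\sup_{y\in\Sigma\setminus\{x\}}\frac{2|(x-y)\cdot\nu(x)|}{|x-y|^2}.
\]
Thus, $1/\mu(x)$ is the largest radius for which both open balls tangent to $\Sigma$ at $x$ miss $\Sigma$. The function $\mu$ is positive and continuous, and $|\kappa_i|\le\mu$. Our measure of curvature is
\[
K=\max\{|A|,2\mu\}.
\]
For a unit vector $\xi$, the symmetrization of $\xi\otimes A$ has squared norm $\frac13(V+2|A\xi|^2)$. As $\nabla A$ is symmetric, this gives
\begin{equation}\label{Kato}
|\nabla|A||^2\le\tfrac13\big(1+2\max_i\kappa_i^2/V\big)|\nabla A|^2\quad\text{where }V>0 .
\end{equation}

\begin{lem}\label{logK}
One has $\cL\log K\ge-w$ in the viscosity sense and in the weak sense.
\end{lem}
\begin{proof}
The two senses agree by \cite{Is}. Where $|A|\ge2\mu$, \eqref{Id} and \eqref{Kato} give
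\[
\cL\log|A|=-w+V^{-1}\big(|\nabla A|^2-2|\nabla|A||^2\big)\ge-w.
\]
It remains to consider a smooth $\psi$ that touches $\mu$ from above at $x$. Choose the sign of $\nu$ so that the supremum is attained, possibly as $y\to x$, without the absolute value. We claim that, in a principal frame at $x$, $\psi_i=0$ when $\kappa_i=\psi$, and
\begin{equation}\label{TwoPt}
\cL\psi+w\psi\ge\sum_{\kappa_i<\psi}\frac{2\psi_i^2}{\psi-\kappa_i}.
\end{equation}
As $\psi-\kappa_i\le2\psi$, this implies $\cL\log\psi\ge-w$.

Set $z=x-y$ and $Z(x,y)=\frac12\psi(x)|z|^2-z\cdot\nu(x)\ge0$. First suppose $Z(x,y)=0$ for some $y\ne x$. The vanishing of $dZ$ shows that $\psi_i|z|^2=-2(\psi-\kappa_i)z_i$. It also shows that $\nu-\psi z$, the reflection of $\nu(x)$ in $z^\perp$, is a unit normal at $y$. Let $e_i'$ be the reflection of $e_i$. Summing the second derivatives of $Z$ along the $(e_i,e_i')$ gives
\[
0\le\tfrac12|z|^2(\Delta\psi+V\psi)+2z\cdot\nabla\psi+H(x)-H(y)-\psi H(x)\,z\cdot\nu-z\cdot\nabla H,
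\]
where $H(y)=\frac12y\cdot(\nu-\psi z)$. By \eqref{SS} and \eqref{Id}, the last four terms add up to $-\frac14|z|^2(\psi+x\cdot\nabla\psi)$. The claim follows in this case.

Otherwise, $\psi=\kappa_1$ at $x$. Let $e$ be any unit vector with $Ae=\psi e$. Along the geodesic $y(s)$ in the direction $e$ one has $Z=-\frac16s^3\nabla_eA(e,e)+O(s^4)$, so $\nabla_eA(e,e)=0$. As $A\le\psi$ near $x$, $\nabla\psi=\nabla A(e,e)$, and so $\psi_e=0$. Apply the second derivative test to $\psi|X|^2-A(X,X)$, where $X$ extends $e_1$, and optimize over $\nabla X$. This gives
\[
\cL\psi\ge(\cL A)_{11}+2\sum_{\kappa_j<\psi}\sum_i\frac{(\nabla_iA_{1j})^2}{\psi-\kappa_j}.
\]
As $\nabla_1A_{1j}=\psi_j$, \eqref{TwoPt} follows.
\end{proof}

\begin{prop}\label{reg}
There is a universal $\eta_0\in(0,\frac15)$ so that, if $x\in\Sigma$, $\sigma\le\frac12$ and $T_\sigma1(x)\le1+\eta_0$, then $\sigma K^2+\sigma^2|\nabla A|^2\le C$ at $x$.
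\end{prop}
\begin{proof}
We work on the flow $M_t$, where Lemma \ref{logK} becomes $\Box\log K\le V$. The function $\Theta_s(x,t)=\int_{M_s}\rho_{x,t}\,d\cH^n$ satisfies
\begin{equation}\label{BoxTheta}
\Box\Theta_s=\frac1{4(t-s)^2}\int_{M_s}\big((y-x)\cdot\nu(x)\big)^2\rho_{x,t}\,d\cH^n\ge0 .
\end{equation}
For $R$ large, let $\phi=1+3\eta_0-\Theta_0-R^{-2}(|x|^2+2nt)$, $0<t\le\frac12$. The set $\{\phi\ge0\}$ is bounded, and on it $\Box\phi\le0$ and $|D\phi|\le Ct^{-1/2}$. Let $t\phi_+^2K^2$ attain its maximum, $N^2$, at $(x_1,t_1)$. We claim $N\le C$.

Suppose $N$ is large. Rescale and translate in time so that $K(x_1,t_1)=1$ and $t_1=0$. Let $\zeta$ be a fixed smooth increasing function of $\phi/\phi(x_1,t_1)$ that is $0$ below $\frac12$ and $1$ above $\frac34$. For $t\in[-2,0]$ one has $|D\zeta|\le C/N$, $\Box\zeta\le C$, and $K\le3$ on $\spt\zeta$. By monotonicity, $1\le\Theta_{-2}\le1+3\eta_0$ on $M_t\cap\spt\zeta$. Let $(x',t')$ maximize
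\[
\log\big((t+1)\zeta K\big)-(\Theta_{-2}-1)/\eta_0,\qquad -1<t\le0 .
\]
The maximum is at least $-3$, so each of $t'+1$, $\zeta$ and $K$ is at least a universal $c$ there. The maximum principle gives $\Box\Theta_{-2}(x',t')\le C\eta_0$. By \eqref{BoxTheta}, the affine function $\ell(y)=(y-x')\cdot\nu(x')$ satisfies $\int_{M_{-2}}\ell^2\rho_{x',t'}\,d\cH^n\le C\eta_0$. By the Cauchy--Schwarz inequality and the entropy bound,
\[
\int_{M_{-2}}\ell^2\rho_{y,t'}\,d\cH^n\le C_L\sqrt{\eta_0}\quad\text{when }|y-x'|\le L.
\]

Now $\Box\ell^2=-2|\nabla\ell|^2$, $\Box|\nabla\ell|^2\le-2V+4V|\nabla\ell|^2$ and $\Box V=2V^2-2|\nabla A|^2$. With $\xi=(t+2)\zeta$, it follows that
\[
\Box(\xi^2|\nabla\ell|^2)\le-\xi^2V+C|\nabla\ell|^2\quad\text{and}\quad\Box(\xi^4V)\le C\xi^2V.
\]
Hence, $\ell^2+a\xi^2|\nabla\ell|^2+a^2\xi^4V$ is a subsolution for a small universal $a$. If $N\ge C_L$, then $\zeta\ge c/2$ on $B_L(x')$, and the monotonicity formula gives
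\[
\ell^2+|\nabla\ell|^2+V\le C_L\sqrt{\eta_0}\quad\text{on }M_{t'}\cap B_L(x').
\]
For $\eta_0$ small, $M_{t'}\cap B_{L/2}(x')$ therefore lies in a union of graphs, over a disk in $\{\ell=0\}$, with $C^2$ norm at most $C_L\eta_0^{1/4}$. There is only one graph, as $\mu(x')\le3$. Thus, $c\le K(x',t')\le C_L\eta_0^{1/4}+8/L$. This is false if we first fix $L$ large and then $\eta_0$ small, which proves the claim.

We conclude that $tK^2\le C$ on $\{\phi\ge\eta_0\}$. At the point $(\sqrt{1-\sigma}\,x,\sigma)$ one has $\phi\ge\frac32\eta_0$ once $R$ is large. Finally, $\Box|\nabla A|^2\le-2|\nabla^2A|^2+CV|\nabla A|^2$ with $C$ universal. Indeed, the reaction terms are contractions of $A\otimes A\otimes\nabla A\otimes\nabla A$ in which no factor is traced with itself; see \cite{DX}. Rescale so that $\sigma=1$, and let $\xi$ be $t-\frac12$ times a cutoff in $\phi$ supported in $\{\phi\ge\eta_0\}$. For a small universal $a$, $\Box(V+a\xi^2|\nabla A|^2)\le C$ on $\{\xi>0\}$. The maximum principle now bounds $|\nabla A|$.
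\end{proof}

This provides cutoff functions that avoid the region of high curvature.

\begin{cor}\label{cut}
For each $a\ge1$ there are smooth functions $\chi_a:\R^{n+1}\to[0,1]$ and $u_a:\R^{n+1}\to[0,\frac32]$ so that:
\begin{enumerate}
\item $1_{\{\chi_a<1\}}\le Cu_a$, $|D\chi_a|\le Cau_a$ and $|Du_a|\le Ca$;
\item $K\le Ca$ and $|\nabla A|\le Ca^2$ at all points of $\Sigma$ within distance $c/a$ of $\spt\chi_a$;
\item $\int u_a\le\frac32m\{K>a\}$ and $m\{\chi_a<1\}\le C_a\,m\{K>a\}^{1+\alpha}$, with $\alpha=\alpha(a)>0$.
\end{enumerate}
Moreover, $m\{K\le c\}\le\frac{11}{10}$ for a universal $c>0$.
\end{cor}
\begin{proof}
For any $a>0$, the map $(y,s)\mapsto y+s\nu(y)$ is injective on $\{K\le a\}\times[-\frac1a,\frac1a]$. Its Jacobian is $\prod(1+s\kappa_i)\ge e^{sH-a^2s^2}$. Integrate the probability density $(4\pi\sigma)^{-1/2}k_\sigma(x,\cdot)$ over its image, and pair $s$ with $-s$ to discard the terms in the exponent that are odd in $s$. This gives
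\[
T_\sigma1_{\{K\le a\}}(x)\cdot(4\pi\sigma)^{-1/2}\int_{-1/a}^{1/a}e^{-s^2/4\sigma-a^2s^2}ds\le1.
\]
So there is a universal $c_0\le\frac12$ with $T_\sigma1_{\{K\le a\}}\le1+\eta_0/2$ when $a^2\sigma\le c_0$. Taking $\sigma=1$ proves the last claim. For $a\ge1$, let $\sigma=c_0a^{-2}$ and $u_a=T_\sigma1_{\{K>a\}}$. Let $\chi_a$ be a fixed smooth function of $u_a$ that is $1$ below $\eta_0/8$ and $0$ above $\eta_0/4$. Proposition \ref{reg} applies wherever $u_a\le\eta_0/2$. Items (1)--(3) now follow from Lemma \ref{T}.
\end{proof}

\section{A family of graphs}
Let $d$ be the signed distance to $\Sigma$, negative in $\Omega$. For $x\in\Sigma$, set
\[
J_x(t)=\prod_i(1+t\kappa_i)e^{-t\kappa_i}\quad\text{if }d(x+t\nu)=t,\qquad J_x(t)=0\quad\text{otherwise}.
\]
Then $J_x(0)=1$, and $J_x$ decreases as $t$ moves away from $0$. The definition of $K$ gives
\begin{gather}
J_x\le1-c\ \text{ on one of the two half-lines where }|t|K(x)\ge4,\label{J1}\\
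1-J_x(t)=\tfrac12\big(1+O(|t|K)\big)Vt^2\ \text{ when }|t|K(x)\le1.\label{J2}
\end{gather}
For $v=|v|e$ with $|v|<1$, let $\gamma=(1-|v|^2)^{-1/2}$ and consider the Lorentz transformation
\[
(y,t)\mapsto\big(y+(\gamma-1)(y\cdot e)e-\gamma tv,\ \gamma(t-v\cdot y)\big)
\]
of $\R^{n+1,1}$. Every timelike line meets the graph of $d$ exactly once. Hence, the image of this graph is the graph of a $1$-Lipschitz function $d_v$ on $\R^{n+1}$. The null line $(x+t\nu,t)$ is mapped to a null line $(Y_x(\beta),\beta)$, where
\[
t=t_x(\beta)=\frac{\beta/\gamma+v\cdot x}{1-v\cdot\nu}.
\]
Set $j_x(\beta)=e^{-\beta^2/4}J_x(t_x(\beta))\le1$. On the interior of the interval $\{j_x>0\}$ one has $d_v(Y_x(\beta))=\beta$, and $Dd_v$ is the unit vector $Y_x'$.

\begin{lem}\label{boost}
If $v$ tends to a unit vector $e$, then $d_v(y)\to-e\cdot y$. For $|v|<1$ and $f\ge0$,
\begin{equation}\label{Coarea}
\int_{\R^{n+1}}f\rho\,dy=\int_\Sigma\int_\R f(Y_x(\beta))\,j_x(\beta)\,d\beta\,dm(x).
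\end{equation}
\end{lem}
\begin{proof}
Fix $(y',\beta)$ with $\beta+e\cdot y'>0$, and let $(y,t)$ be its preimage. As $v\to e$, $t\to\infty$, $t-y\cdot v/|v|\to0$ and the part of $y$ orthogonal to $v$ stays bounded. Pick $x_*\in\Sigma$ with $x_*\cdot e>0$. Then $d(y)\le|y-x_*|=t-x_*\cdot e+o(1)<t$, so $d_v(y')<\beta$. The case $\beta+e\cdot y'<0$ is symmetric.

The map $(x,\beta)\mapsto Y_x(\beta)$ is, up to null sets, a bijection from $\{j>0\}$ to $\R^{n+1}$. The vector $(\nu,1)$ is null and orthogonal to $T_x\Sigma$. Hence, for fixed $\beta$, the map induces the metric $(I+tA)^2$ on $\Sigma$ and has unit normal $Y_x'$. So its Jacobian is $\prod(1+t\kappa_i)$. Finally, $|Y_x|^2-\beta^2=|x+t\nu|^2-t^2=|x|^2+4tH$ by \eqref{SS}.
\end{proof}

Let $\varphi(z)=(2\pi)^{-1/2}e^{-z^2/2}$. For a function $h$ on $\R^{n+1}$, define the weighted area
\[
\cA(h)=\int_{\R^{n+1}}\sqrt{1+|Dh|^2}\,\varphi(h)\,\rho\,dy .
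\]
One may think of $z$ as the radial variable near a sphere of very large dimension. Note that $\cA(0)=\sqrt2$.

\begin{prop}\label{width}
Let $h_{v,b}$, for $|v|\le1$ and $b\in\R$, be uniformly Lipschitz functions that depend continuously on $(v,b)$ in $C^0_{loc}$. Suppose, for some $s>0$, that $h_{v,b}=(b-d_v)/s$ when $|v|+|b|\ge1$. Then $\sup\cA(h_{v,b})\ge\sqrt2$.
\end{prop}
\begin{proof}
In this proof $n$ is fixed. Let $1<a<2$, and solve
\[
u_\tau=\Big(\delta_{ij}-\frac{u_iu_j}{1+|Du|^2}\Big)u_{ij}-\frac12y\cdot Du+\frac a2u,\qquad u(\cdot,0)=\sqrt{2/a}\;h_{v,b}.
\]
The substitution $u=e^{a\tau/2}U(e^{-\tau/2}y,1-e^{-\tau})$ turns this into graphical mean curvature flow with $1+|DU|^2$ replaced by $(1-t)^{a-1}+|DU|^2$. As in \cite{EH}, the Lipschitz bound on $U$ is preserved, so this equation is uniformly parabolic on compact subintervals of $[0,1)$. Thus, there is a unique Lipschitz solution for all $\tau$. It depends continuously on $(v,b)$, and its higher derivatives are bounded, uniformly in $y$ and $(v,b)$, on compact intervals of positive times. This is the gradient flow of
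\[
\cA_a(u)=\sqrt{a/4\pi}\int_{\R^{n+1}}\sqrt{1+|Du|^2}\,e^{-au^2/4}\rho\,dy,
\]
so $\cA_a(u(\cdot,\tau))\le\cA_a(u(\cdot,0))\le\cA(h_{v,b})$.

The graph of $u$ moves with velocity $-H\nu+BX$, where $X=(y,z)$ and $B(y,z)=\frac12(y,az)$. As $B\ge\frac12$, its curvature and the vertical component of its normal satisfy
\begin{align*}
(\partial_\tau-\Delta)\nu_z&=\big(V+\nu\cdot B\nu-\tfrac a2\big)\nu_z,\\
(\partial_\tau-\Delta)V&\le-2|\nabla A|^2+2\big(V+\nu\cdot B\nu-1\big)V .
\end{align*}
By the maximum principle, $e^{(2-a)\tau}\sup V/\nu_z^2$ does not increase. Hence, $\sup V\to0$ as $\tau\to\infty$, uniformly in $(v,b)$.

Fix $\tau$ and consider the map $(v,b)\mapsto(Du(0,\tau),u(0,\tau))$. When $|v|=1$, $u$ is affine and $Du$ is a positive multiple of $v$. When $|b|$ is large, $u(0,\tau)$ has the sign of $b$. So the map has degree one and must vanish somewhere. The corresponding graphs are horizontal at the origin, and so converge to $\{z=0\}$ in $C^1_{loc}$ as $\tau\to\infty$. Therefore, $\sup\cA(h_{v,b})\ge\cA_a(0)=\sqrt a$. Now let $a\to2$.
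\end{proof}

In the next lemma $o(\cdot)$ refers to $s\to0$ with $L$ fixed, and is uniform in $\Sigma$, $v$ and $b$.

\begin{lem}\label{area}
Let $q\ge s/2$ be a function on $\R^{n+1}$ with Lipschitz constant at most $Ls$. Let $|v|<1$ and $h=(b-d_v)/q$. For $x\in\Sigma$ and $|z|\le s^{-1/4}$, let $\beta_z$ solve $\beta_z=b-z\,q(Y_x(\beta_z))$. Then
\[
\cA(h)\le\int_\Sigma\int_{|z|\le s^{-1/4}}\Big[j_x(\beta_z)+\big(\tfrac12+o(1)\big)\big(q^2+z^2|Dq|^2\big)\Big]\varphi(z)\,dz\,dm+o(s^2),
\]
where $q$ and its pointwise Lipschitz constant $|Dq|$ are evaluated at $Y_x(\beta_z)$.
\end{lem}
\begin{proof}
As $|Dh|\le C_L(1+|h|)/s$, the set $\{|h|>s^{-1/4}\}$ contributes $o(s^2)$. Let a prime denote the derivative along the line $Y_x$. Since $Dh=-(Dd_v+hDq)/q$, one has $h'=-(1+hq')/q$ and
\[
\sqrt{1+|Dh|^2}=\frac1q\sqrt{1+2hq'+h^2|Dq|^2+q^2}\le-h'+\frac{q^2+h^2|Dq|^2}{2q}.
\]
Where $|h|\le s^{-1/4}$, $-h'=(1+o(1))/q$. Apply \eqref{Coarea} and substitute $z=h$.
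\end{proof}

When $q=s$ and $|v|=1$, one computes that $\cA(h)\le\sqrt{1+s^2}$. So, taking $q=s\to0$ in the last two results,
\begin{equation}\label{Root2}
F(\Sigma)\ge\sqrt2 .
\end{equation}

\section{Boosts lose area}
From now on $\Sigma=\Sigma_i$ is a sequence of self-shrinkers as in Section 2, of arbitrary dimensions $n=n_i\ge2$. We usually drop the index $i$. In this section we show that, if $F(\Sigma_i)\to\sqrt2$, then $\cA$ can only be near its maximum when $(v,b)$ is small. The scenario to be excluded is that $\Sigma_i$ looks like a union of flat pieces. We begin with a single piece.

\begin{lem}\label{flat}
If $\int(x\cdot e_i)^2\to0$ for some unit vectors $e_i$, then $F(\Sigma_i)\to1$.
\end{lem}
\begin{proof}
Let $\ell=x\cdot e$, so $\int|\nabla\ell|^2=\frac12\int\ell^2\to0$. Let $Q_\tau=e^{\tau\cL}$, a Markov semigroup that preserves $m$. By the monotonicity formula, $Q_\tau f\le T_\sigma f$ for bounded $f\ge0$ and $\sigma=1-e^{-\tau}$. Fix a small $\eta$. Let $G$ be the set of points where $|\ell|\le\eta^4$ and $\int_0^\tau Q_s|\nabla\ell|^2ds\le\eta^4\tau$ for all $\tau>0$. By the maximal ergodic theorem \cite[VIII.7]{DS}, $m(\Sigma\setminus G)\to0$.

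Suppose $x,x'\in G$ and $x-x'=re$ with $r>0$. Let $\tau=r^2/\eta^2$. Under the kernel $Q_\tau(x,\cdot)$, the function $\ell$ has mean $e^{-\tau/2}\ell(x)$, which is within $\eta^2r^2$ of $\ell(x)$. Its variance is $2\int_0^\tau e^{s-\tau}Q_s|\nabla\ell|^2(x)\,ds\le2\eta^2r^2$. The same holds at $x'$. With $S=\{\ell>\ell(x)-r/2\}$, Chebyshev's inequality and Lemma \ref{T} give
\[
2-C\eta^2\le T_\sigma1_S(x)+T_\sigma1_{\Sigma\setminus S}(x')\le\tfrac32+Cr/\sqrt\sigma\le\tfrac32+C\eta ,
\]
which is false. Hence, $G$ projects injectively to $e^\perp$. As $|\nabla\ell|^2\le\eta^4$ on $G$, $m(G)\le(1-\eta^4)^{-1/2}$. Let $\eta\to0$.
\end{proof}

\begin{prop}\label{loss}
If $F(\Sigma_i)\to\sqrt2$, then there are $a,c_1\in(0,1)$ so that, for all large $i$, all unit vectors $e$ and all $\theta\in(0,1]$,
\[
\int_{\{|x\cdot e|\ge a\}}\big(1-J_x(\theta\sgn(x\cdot e))\big)\ge c_1\theta^2 .
\]
\end{prop}
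\begin{proof}
If not, then along a subsequence there are $e=e_i$, $\theta=\theta_i$ and $a=a_i\to0$ for which the integral, $\varepsilon$, is $o(\theta^2)$. By decreasing $\theta$ and then increasing $a$, we may assume $\theta\le a\to0$. We pass to further subsequences freely.

Write $\ell(y)=y\cdot e$, and extend $\nu$ to $\R^{n+1}$ as $Dd$. Fix a smooth $\zeta\ge0$ supported in $(\frac12,1)$ with integral one. On $O=\{|\ell|>2a\}$, set $f=\theta^{-1}\zeta(d\sgn(\ell)/\theta)$ and $\tilde m=f\rho\,dy$. Let $\Psi(y,\nu)$ be uniformly bounded, uniformly Lipschitz in $y$, and zero on a fixed slab $\{|\ell|\le r\}$. By \eqref{Coarea} with $v=0$,
\begin{equation}\label{Same}
\int\Psi\,d\tilde m-\int\Psi\,dm\to0 .
\end{equation}

\emph{Step 1: Cutting along the values of $\nu$ preserves stationarity.} We claim that
\begin{equation}\label{TV}
\int_Of\rho\,|D\nu|\to0,
\end{equation}
where $|D\nu|$ is the total variation measure for the Hilbert--Schmidt norm. By symmetry, we may work on $\{\ell>2a,\ 0<d<\theta\}$. There $d$ is locally semiconcave. Consider the measure $\Xi=-(\Delta d-\frac12y\cdot Dd+\frac12d)$. By \eqref{Coarea}, for test functions $\psi$,
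\[
\int\psi\rho\,d\Xi=\int(D_\nu\psi-\tfrac12d\,\psi)\rho\,dy=\int_\Sigma\int\psi\,e^{-t^2/4}\,(-dJ_x(t))\,dm .
\]
So $\Xi\ge0$, and $\rho\,\Xi$ has mass at most $\varepsilon$ on this region. The singular part of $D^2d$ is negative semidefinite, with trace $-\Xi^{sing}$. The absolutely continuous part has eigenvalues $0$ and $\kappa_i/(1+\kappa_id)$, while $\Xi^{ac}=\sum\kappa_i^2d/(1+\kappa_id)$. Treating separately the eigenvalues of size below and above $1/d$ gives $|D^2d|\le C(\sqrt{\Xi^{ac}/d}+\Xi)$. Hence, the integral in \eqref{TV} is at most $C(\sqrt\varepsilon+\varepsilon)/\theta\to0$.

Let $u$ be a Lipschitz function of $\nu$, and let $X$ be a vector field that is bounded in $C^1$ and supported in $O$. Then
\begin{equation}\label{Stat}
\Big|\int u\,\big(\Div X-\nu\cdot D_\nu X-\tfrac12y\cdot X\big)d\tilde m\Big|\le\sup|X|\Big(\int_Of\rho\,|Du|+\int|u|\,d\mathfrak e\Big),
\end{equation}
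where $\mathfrak e$ is a measure on $\Sigma$ of mass at most $C(\varepsilon+\theta^2)/\theta\to0$. To see this, integrate the first and third terms by parts in $\R^{n+1}$. Besides the term in $Du$, this produces $-\int u\,(X\cdot\nu)(D_\nu f)\rho\,dy$. Integrate the latter by parts along the normal segments, using \eqref{Coarea}. As $u$ and $\nu$ are constant on these segments, one obtains $\int u\,\nu\cdot D_\nu X\,d\tilde m$ and the error $\int_\Sigma u\int f\,(X\cdot\nu)\,dj_x\,dm$.

\emph{Step 2: Nearby points have nearby tangent planes.} For each $\eta\in(0,\frac12)$ there are $\sigma=\sigma_i\in[c(\eta),\eta]$ with
\begin{equation}\label{Tilt}
\int_\Sigma\int_\Sigma k_\sigma(x,y)\,|\nu(x)\wedge\nu(y)|^2\,d\cH^n(y)\,dm(x)\le\eta .
\end{equation}
Indeed, Item (4) of Lemma \ref{T}, applied to $T_\sigma1$, gives $\int_0^\infty\!\int W\,dm\,d\tau\le C$. So $\sigma\int W\le c\eta$ for some $\sigma\in[2c(\eta),\eta]$. For each $x$, apply the monotonicity formula on $[0,\sigma/2]$ to the function $((y-\sqrt{1-\sigma}x)\cdot\nu(x))^2$, whose image under $\Box$ is $-2|\nu(x)\wedge\nu|^2$. Integrating in $x$ gives \eqref{Tilt} at some scale in $[\sigma/2,\sigma]$.

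\emph{Step 3: Splitting.} Let $E=E_i$ be a subspace containing $e$, and let $\Pi$ be the projection to $E^\perp$. Let $m'$ be either $m$, or $u\tilde m$ with $0\le u\le1$ and $\int_Of\rho|Du|\to0$. Suppose $\int|\Pi\nu|\,dm'\to0$. Let $G$, $DG$ and $\|D^2G\|$ be uniformly bounded, and in the second case let $G$ vanish on a fixed slab $\{|\ell|\le r\}$. If $\bar G$ is the Gaussian average of $G$ over $E^\perp$, then
\begin{equation}\label{Split}
\int(G-\bar G)\,dm'\to0 .
\end{equation}
We use Stein's method. Let $P^\perp_\tau$ be the Ornstein--Uhlenbeck semigroup of $E^\perp$, and set $X=\int_0^\infty\Pi DP_\tau^\perp G\,d\tau$. Then $|X|+\|DX\|\le C$, $\Div X-\frac12y\cdot X=\bar G-G$ and $|\nu\cdot D_\nu X|\le C|\Pi\nu|$. So \eqref{Split} follows from \eqref{Stat}, or from \eqref{SS} when $m'=m$.

\emph{Step 4: Sheets.} A \emph{sheet} is a sign $\pm$ and a sequence of unit vectors $\omega=\omega_i$ so that, for some $r>0$,
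\[
\lim_{\eta\to0}\liminf_im\{|\nu\wedge\omega|\le\eta,\ \pm\ell\ge r\}>0 .
\]
Consider a sheet, say with sign $+$. Let $u$ be a cutoff in $\nu$ that is $1$ for $|\nu\wedge\omega|\le\eta_i$ and $0$ for $|\nu\wedge\omega|\ge2\eta_i$. We may let $\eta_i\to0$ so slowly that $\int_Of\rho|Du|\to0$ and $\lim_{\eta\to0}\limsup_im\{\eta_i\le|\nu\wedge\omega|\le\eta\}=0$.

Let $E$ be a plane containing $e$ and $\omega$, identified with $\R^2$ so that these vectors converge. By \eqref{Same} and \eqref{Stat}, the projections of $um$ to $E$ converge on $\{\ell>0\}$ to a measure that is stationary for the Gaussian area and has constant normal $\omega$. Fields $X$ parallel to $\omega$ show that it lies on the ray $\{y\cdot\omega=0,\ \ell>0\}$. Fields orthogonal to $\omega$ show that it is a constant $N>0$ times the Gaussian length of this ray. Its mass is $N/2$.

We claim $N\ge1$. Let $\psi=\psi(\ell)\ge0$ be smooth, non-zero and compactly supported in $(0,\infty)$. Let $\sigma$ be as in \eqref{Tilt}. As $T_\sigma1\ge1$, \eqref{Tail}, \eqref{Tilt} and the choice of $\eta_i$ give
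\[
\int\psi u\,T_\sigma(\psi u)\ge\int\psi^2u-o(1),
\]
as $i\to\infty$ and then $\eta\to0$. Let $P$ be the half-hyperplane $\{y\cdot\omega=0,\ \ell>0\}$. By Lemma \ref{T}, \eqref{Split} applies to each of the two variables on the left in turn. So $um$ may be replaced by $N\rho\,\cH^n|_P$ in both. In the limit, $N^2\int_P\psi^2\rho\,d\cH^n\ge N\int_P\psi^2\rho\,d\cH^n$, proving the claim.

Call two sheets distinct if their signs differ or $\liminf|\omega\wedge\omega'|>0$. Each carries mass at least $\frac12$, so there are at most two distinct sheets. Pass to a subsequence with as many as possible.

\emph{Step 5: The sheets carry all the mass away from $\{\ell=0\}$.} Suppose this fails, say in $\{\ell>0\}$. Then there is a function $u=\psi(\ell)u_0(\nu)$ with values in $[0,1]$ and $\lim\int u^2>0$. Here $\psi$ is as above, and $u_0$ is even, uniformly Lipschitz and zero on a fixed neighborhood of the normals of the sheets of sign $+$.

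Given $\eta>0$, choose $b_j\ge0$ supported in $[(j-1)\eta,(j+1)\eta]$ with $\sum b_j^2=1$ and $|b_j'|\le C/\eta$. Let $\xi$ be a standard Gaussian vector in $\R^{n+1}$, and set
\[
u_j=u\,b_j(|\xi\cdot\nu|),\qquad \Phi(\sigma)=\mathbb E\sum_j\int u_j\,T_\sigma u_j\,d\tilde m .
\]
Apply Item (4) of Lemma \ref{T}, discard $W\ge0$, and use \eqref{Stat} with $X=\psi\,DT_\sigma u_j$. As $\mathbb E|D(\xi\cdot\nu)|\le|D\nu|$ and $\sum_ju_j\le2$, \eqref{TV} gives $\partial_\tau\Phi\ge-C_\psi\sigma^{-1/2}$ for large $i$. Now take $\sigma_0$ from Step 2, with $\eta^4$ in place of $\eta$. Since
\[
\mathbb E\Big(\sum_j|u_j(x)-u_j(y)|^2\Big)^{1/2}\le C|\ell(x)-\ell(y)|+C\eta^{-1}|\nu(x)\wedge\nu(y)|,
\]
\eqref{Same} gives $\Phi(\sigma_0)\ge\int u^2-C\eta-o(1)$. Hence, there is a small $\sigma_1$, independent of $\eta$, with $\Phi(\sigma_1)\ge\frac12\int u^2$ for $\eta$ small and $i$ large.

On the other hand, let $m_j=\int u_j$, so $\sum m_j\le3$. By \eqref{Same}, Item (3) of Lemma \ref{T} and H\"older's inequality, there is an $\alpha'\in(0,1)$ with
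\[
\Phi(\sigma_1)-o(1)\le C\,\mathbb E\sum_jm_j^{1+\alpha'}\le C\Big(\mathbb E\sum_jm_j^2\Big)^{\alpha'}.
\]
The probability that $|\xi\cdot\nu|$ and $|\xi\cdot\nu'|$ differ by at most $2\eta$ is at most $C\eta/|\nu\wedge\nu'|$. Therefore,
\[
\iint u(x)u(y)\min\Big\{1,\frac{C\eta}{|\nu(x)\wedge\nu(y)|}\Big\}\ge c
\]
for large $i$, with $c>0$ independent of $\eta$. Letting $\eta\to0$ slowly produces a new sheet, a contradiction.

\emph{Step 6: Conclusion.} Let $E$ be a three-dimensional space that contains $e$ and the normals of the sheets. By Step 5 and \eqref{Cacc}, $\int|\Pi\nu|\to0$. So the projections of $(m,\nu)$ to $E$ converge to the Gaussian measure of a $2$-varifold in $\R^3$. This varifold has Gaussian area $\sqrt2$ and satisfies \eqref{SS} weakly. By \eqref{Split}, the bounds $1\le T_\sigma1\le\frac32$ pass to the limit, so its density lies between $1$ and $\frac32$ on its support. It consists of at most two half-planes through the origin and a part that lies in, and is tangent to, $\{\ell=0\}$. Hence, $x\cdot\nu=0$ on it, and it is stationary. By the constancy theorem, it is the cone over a geodesic network with multiplicities at least $1$.

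A junction of the network would have density at least $\frac32>\sqrt2$, which the monotonicity formula forbids. So the cone is a plane. By \eqref{Tail}, Lemma \ref{flat} applies, and $F(\Sigma_i)\to1$. This contradiction completes the proof.
\end{proof}

\section{Self-shrinkers with entropy close to $\sqrt2$}
In this section we prove the following, which holds with no assumption on the dimensions.

\begin{thm}\label{measure}
If $F(\Sigma_i)\to\sqrt2$, then $m\{|w|+\mu>\eta\}\to0$ for every $\eta>0$.
\end{thm}

Constants may now depend on the sequence, but not on $i$. We first combine the results of the last two sections to bound the instability of $\Sigma$.

\begin{prop}\label{stab}
Suppose $F(\Sigma_i)\to\sqrt2$. Let $g\ge\frac12$ and $\Gamma\ge|Dg|$ be sequences of uniformly bounded, uniformly Lipschitz functions on $\R^{n+1}$ with $\limsup_i\int(g^2+\Gamma^2)\le B$. Then:
\begin{enumerate}
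\item $\limsup_im\{sgK\ge1\}\le C_Bs^2$ for all sufficiently small $s$, where $C_B$ depends on $g$ and $\Gamma$ only through $B$;
\item $\limsup_i\big(\int_{\{K\le L\}}Vg^2-\int(\frac12g^2+\Gamma^2)\big)\le0$ for every $L$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\iota=1$ for Item (1) and $\iota=0$ for Item (2). Set
\[
q=sg+\iota\,\frac{s|v\cdot y|}{s+|v|}\quad\text{for }|v|+|b|\le\tfrac14,\qquad q=s\quad\text{for }|v|+|b|\ge\tfrac12,
\]
and interpolate linearly in between. Let $h_{v,b}=(b-d_v)/q$. Cutting $q$ off to $s$ outside a large ball makes this family uniformly Lipschitz and changes $\cA$ arbitrarily little. So Proposition \ref{width} gives $(v,b)$ with $\cA(h_{v,b})\ge\sqrt2-s^3$, and necessarily $|v|<1$. For $i$ large, $F(\Sigma)\le\sqrt2+s^3$, and Lemma \ref{area} yields
\begin{equation}\label{Key}
\iint(1-j_x(\beta_z))\,\varphi\,dz\,dm\le\big(\tfrac12+o(1)\big)\iint\big(q^2+z^2|Dq|^2\big)\varphi\,dz\,dm+o(s^2).
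\end{equation}
In this proof $o(\cdot)$ refers to $s\to0$. Write $v=|v|e$.

The left side of \eqref{Key} is at least $c\min\{1,|v|^2+b^2\}$. To see this, let $a$ be as in Proposition \ref{loss}. If $|b|\ge a|v|/2$, use that $|\beta_z|\ge|b|$ for $z$ of one sign. Otherwise, let $|x\cdot e|\ge a$. Then $\sgn(x\cdot e)\,t_x(\beta_z)\ge a|v|/4$ for $z$ of one sign, and Proposition \ref{loss} applies.

For $|v|\le\frac12$ one has $|Y_x(\beta)-x|\le C(|\beta|+|v\cdot x|)$. Hence,
\[
q(Y_x(\beta_z))=(1+o(1))\,q(x)+O\big(s(|b|+|v\cdot x|)\big).
\]
By \eqref{Tail}, the right side of \eqref{Key} is $O(s^2)$, and so $|v|+|b|=O(s)$. On $\{|x\cdot e|\le s^{-1/2}\}$ it follows that $q(Y_x(\beta_z))=(1+o(1))q(x)$ and $\Gamma(Y_x(\beta_z))=\Gamma(x)+o(1)$. The complement of this set is negligible by \eqref{Tail}. So, for small $s$, the right side of \eqref{Key} is at most $C_Bs^2$, and $|v|+|b|\le C_Bs$.

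Let $\iota=1$. Then $|b|+|v\cdot x|+sg(x)\le C_Bq(x)$. Thus, after increasing $C_B$, $\pm t_x(\beta_z)\ge4sg(x)$ whenever $\mp z\ge C_B$. By \eqref{J1}, the left side of \eqref{Key} is at least $c_B\,m\{sgK\ge1\}-o(s^2)$. This proves Item (1).

Let $\iota=0$. For bounded $z$ and $x\cdot e$, one has $\beta_z=b-szg(x)+o(s)$ and $t_x(\beta_z)=b+v\cdot x-szg(x)+o(s)$. The cross terms in their squares are odd in $z$. By \eqref{J2}, the left side of \eqref{Key} is at least $s^2\big(\frac14\int g^2+\frac12\int_{\{K\le L\}}Vg^2-o(1)\big)$. The right side is at most $\frac12s^2\big(\int(g^2+\Gamma^2)+o(1)\big)$. This proves Item (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
\emph{Step 1: High curvature is negligible.} Let $\bar m(a)=\limsup_im\{K>a\}$. Proposition \ref{stab} with $g=1$ gives $\bar m(a)\le Ca^{-2}$, and $\limsup_i\int_{\{K\le L\}}V\le1$ for all $L$. Now use Corollary \ref{cut} to define
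\[
g=1+N^{-1/2}\sum_{j=1}^N(1-\chi_{2^j}),\qquad\Gamma=CN^{-1/2}\sum_{j=1}^N2^ju_{2^j}.
\]
For $j\le l$, $\limsup_i\int u_{2^j}u_{2^l}\le C\bar m(2^l)\le C4^{-l}$. Hence, $B$ may be taken independent of $N$. As $g\ge\sqrt N$ on $\{K>C2^N\}$, Proposition \ref{stab} gives $\limsup_{a\to\infty}a^2\bar m(a)\le C/N$. It also gives $\limsup_i\int_{\{C2^N<K\le L\}}V\le C/N$ for all $L$. That is,
\begin{equation}\label{UI}
\lim_{a\to\infty}a^2\bar m(a)=0\quad\text{and}\quad\lim_{L\to\infty}\sup_{L'}\limsup_i\int_{\{L<K\le L'\}}V=0 .
\end{equation}

\emph{Step 2: A lower bound for the mean of $V$.} In this step $o(1)$ refers to $i\to\infty$ followed by $N\to\infty$. Let $\chi=N^{-1}\sum_{j=N+1}^{2N}\chi_{2^j}$. By \eqref{UI} and the computation in Step 1, $N\int|\nabla\chi|^2=o(1)$ and $\int(1-\chi)=o(1)$. On $\spt\chi$, $\log K\le2N$ for $N$ large, so $\vartheta=3N/(3N-\log K)$ takes values in $(0,3]$. Test Lemma \ref{logK} with $\chi^2\vartheta$. As $\nabla\vartheta=\vartheta^2\nabla\log K/3N$,
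\[
\int\chi^2\vartheta w\ge\frac1{6N}\int\chi^2\vartheta^2|\nabla\log K|^2-6N\int|\nabla\chi|^2\ge\frac N6\int\chi^2|\nabla\vartheta|^2-o(1).
\]
The left side is bounded above by Step 1. So, by \eqref{Poin}, $\chi\vartheta$ is within $o(1)$ of a constant in $L^2$. For $L$ large, the set $\{c<K\le L\}$ has measure at least $\frac15$ by Corollary \ref{cut}, and $\vartheta=1+o(1)$ on it. Hence, the constant is $1+o(1)$. Combining $\int\chi^2\vartheta w\ge-o(1)$ with \eqref{UI}, we obtain
\begin{equation}\label{Mean}
\liminf_{L\to\infty}\liminf_i\int_{\{K\le L\}}w\ge0 .
\end{equation}

\emph{Step 3: $w\to0$ in measure.} Fix $a\ge1$. By Item (2) of Corollary \ref{cut}, in a ball of radius $c/a$ about any point of $\Sigma\cap\spt\chi_a$, $\Sigma$ is a single graph with small gradient. So $\chi_aw$ is uniformly bounded and uniformly Lipschitz for the Euclidean distance. Extend it to a function $G$ on $\R^{n+1}$ with the same bounds. Item (2) of Proposition \ref{stab}, with $g=1+tG$, $t>0$ small and $L$ large, gives
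\[
\limsup_i\Big(\int_{\{K\le L\}}w-\tfrac12m\{K>L\}+2t\int\chi_aw^2\Big)\le C_at^2 .
\]
Let $L\to\infty$, use \eqref{Mean}, and let $t\to0$. Then $\int\chi_aw^2\to0$. As $\limsup_im\{\chi_a<1\}\le Ca^{-2}$ and $a$ is arbitrary, $w\to0$ in measure.

\emph{Step 4: $\mu\to0$ in measure.} By \eqref{Coarea} with $v=0$ and $f=1$,
\begin{equation}\label{HK}
\int I=\sqrt2,\quad\text{where}\quad I(x)=(2\pi)^{-1/2}\int_\R e^{-t^2/4}J_x(t)\,dt\le\sqrt2 .
\end{equation}
By H\"older's inequality, $I\le\prod_iI_0(\kappa_i,V)^{\kappa_i^2/V}$, where
\[
I_0(\kappa,V)=(2\pi)^{-1/2}\int_\R e^{-t^2/4}\big[(1+t\kappa)_+e^{-t\kappa}\big]^{V/\kappa^2}dt .
\]
This function extends continuously to $\kappa=0$, and $I_0(0,\frac12)=1$. For $\kappa\ne0$, the substitution $r=(1+t\kappa)/|\kappa|$ gives $I_0(\kappa,\frac12)=\sqrt2/\Lambda_{1/(2\kappa^2)}<1$. By Step 3, $(I-1)_+\to0$ in measure. As $F(\Sigma)\to\sqrt2$, \eqref{HK} forces $I\to1$ in measure, and so $\max_i|\kappa_i|\to0$ in measure. Consequently, $\prod(1+t\kappa_i)e^{-t\kappa_i}\to e^{-t^2/4}$, locally uniformly in $t$. So $I\to1$ is only possible if the interval $\{J_x>0\}$ exhausts $\R$. That is, $\mu\to0$ in measure.
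\end{proof}

\section{Proof of Theorem \ref{main}}\label{S:main}
Suppose the theorem fails for some $\epsilon>0$. Then there are self-shrinkers $\Sigma=\Sigma_i$, with $n\to\infty$, that satisfy \eqref{Bound} and are neither hyperplanes nor round cylinders. By \cite{La}, $\nabla A\not\equiv0$. By \eqref{Root2}, $F(\Sigma)\to\sqrt2$, so Theorem \ref{measure} applies. Let $\chi=\chi_4$, and set
\[
p=m\{\chi<1\},\qquad\delta=\int\chi^2|\nabla A|^2,\qquad P_j=\sum_i\kappa_i^j .
\]
On $\spt\chi$ the functions $K$, $|\nabla A|$ and $|\nabla\chi|$ are at most $C$. As $K\to1/\sqrt2$ in measure, $p\to0$. Multiplying $\frac12\cL w=|\nabla A|^2-Vw$ by $\chi^2$ and by $\chi^2w$ gives
\begin{gather}
\delta=\int\chi^2\big(\tfrac12w+w^2\big)+O(p),\label{S1}\\
\int\chi^2Vw^2=\frac12\int\chi^2|\nabla w|^2+\int\chi^2w|\nabla A|^2+O(p).\label{S2}
\end{gather}
In particular, $\delta\to0$. We first show that the region where the curvature is not pinched is much smaller than $\delta$.

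\begin{lem}\label{good}
For $i$ large, $\delta>0$. Moreover, there are sets $G\subset\{\chi=1\}$ with $m(\Sigma\setminus G)=o(\delta)$ and $\sup_G(|w|+P_4)\to0$. In particular, $p=o(\delta)$.
\end{lem}
\begin{proof}
Fix $\eta>0$, and let $S_\eta=\{\chi=1,\ |w|+P_4>\eta\}$. Apply \eqref{Small} to the function
\[
\chi\min\big\{1,\big(2\eta^{-1}(|w|+P_4)-1\big)_+\big\}.
\]
It vanishes off a set whose measure tends to zero, and its energy is at most $C_\eta(\delta+p)$. Hence, $m(S_\eta)=o(\delta+p)$. With $\eta=\frac14$, \eqref{S2} now gives $\int\chi^2w^2\le C(\delta+p)$.

Next, let $u=(\log(K/2))_+$. Testing Lemma \ref{logK} with $\chi^2u$ gives $\int|\nabla(\chi u)|^2\le\int\chi^2uw+Cp$. As $m\{u>0\}\to0$, \eqref{Small} implies $\int\chi^2u^2\le C(\delta+p)$. So $m\{K>4\}\le C(\delta+p)$, and Item (3) of Corollary \ref{cut} gives $p\le C(\delta+p)^{1+\alpha}$. Since $p\to0$, $p\le C\delta^{1+\alpha}$. If $\delta=0$, then $p=0$ and $\nabla A\equiv0$, which was excluded. Finally, take $G=\{\chi=1\}\setminus S_\eta$ with $\eta\to0$ slowly.
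\end{proof}

The next lemma is the only place where the constant $\frac14$ in \eqref{Bound} is used.

\begin{lem}\label{bigH}
One has $\liminf_i\frac1n\int\chi^2H^2>0$.
\end{lem}
\begin{proof}
On $G$, \eqref{Kato} gives $|\nabla w|^2\le(\frac23+o(1))|\nabla A|^2$. By Lemma \ref{good}, \eqref{S2} and \eqref{S1},
\begin{equation}\label{S3}
\int_Gw^2=\int\chi^2|\nabla w|^2+o(\delta)\le\big(\tfrac23+o(1)\big)\delta,\qquad\frac12\int_Gw=\delta-\int_Gw^2+o(\delta).
\end{equation}
We now expand the function $I$ of \eqref{HK} on $G$. As $\log(1+t)$ lies below its fifth Taylor polynomial,
\[
e^{-t^2/4}J_x(t)\le e^{-t^2/2}\exp\big(-\tfrac12wt^2+\tfrac13P_3t^3-\tfrac14P_4t^4+\tfrac15P_5t^5\big).
\]
Let $r=|w|+P_4^{1/2}$. Then $P_3^2\le VP_4\le r^2$ and $|P_5|\le r^{5/2}$. Expand the exponential for $|t|\le r^{-1/10}$, and use $J_x\le1$ elsewhere. The result is
\[
I\le1-\tfrac12w+\tfrac38w^2-\tfrac34P_4+\tfrac56P_3^2+o(w^2+P_4).
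\]
By \eqref{S3}, $\int_G(\frac12w-\frac38w^2)\ge(1-\frac{11}8\cdot\frac23-o(1))\delta$. So \eqref{HK} gives
\begin{equation}\label{Exp}
F(\Sigma)-\sqrt2=\int(1-I)\ge\big(\tfrac1{12}-o(1)\big)\delta+\int_G\Big(\big(\tfrac34-o(1)\big)P_4-\tfrac56P_3^2\Big).
\end{equation}
As $P_3^2\le VP_4$, \eqref{Bound} implies $\delta+\int\chi^2P_4\le C/n$.

Suppose $\int\chi^2H^2=o(n)$ along a subsequence. Then $\int\chi^2|HP_3|\to0$. By the Cauchy--Schwarz inequality,
\[
P_4-\frac{P_3^2}V=\sum_i\Big(\kappa_i^2-\frac{P_3}V\kappa_i\Big)^2\ge\frac1n\Big(V-\frac{HP_3}V\Big)^2 .
\]
As $\frac3{4V}\ge\frac56$ on $G$, the last integral in \eqref{Exp} is at least $(\frac3{16}-o(1))\sqrt2/n$.

To bound $\delta$ from below, differentiate $2\nabla H=Ax^\top$ and contract with $A$. This gives
\[
2\langle A,\nabla^2H\rangle=V+\tfrac12x\cdot\nabla w-2HP_3 .
\]
The weighted divergence of $A$ is $\nabla H-\frac12Ax^\top=0$, and $|\nabla H|\le\sqrt n|\nabla A|$. Hence, $\int\chi^2\langle A,\nabla^2H\rangle=O(\sqrt n\,p)\to0$, and so $\int\chi^2x\cdot\nabla w\to-\sqrt2$. As $\int|x|^2=2nF(\Sigma)$, this forces $\int\chi^2|\nabla w|^2\ge(\frac12-o(1))\sqrt2/n$. By \eqref{S3}, $\delta\ge(\frac34-o(1))\sqrt2/n$. Thus, \eqref{Exp} yields
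\[
F(\Sigma)-\sqrt2\ge\big(\tfrac1{16}+\tfrac3{16}-o(1)\big)\sqrt2/n,
\]
which contradicts \eqref{Bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\tilde w=w\,1_{\spt\chi}$ and
\[
\cQ(f,g)=\int\big(\nabla f\cdot\nabla g-\tilde wfg\big).
\]
The function $\tilde w$ is bounded and tends to zero in measure. By \eqref{Small} and the Poincar\'e inequality, for $i$ large,
\begin{equation}\label{Gap}
\cQ(f,f)\ge c\|f\|_{H^1}^2\quad\text{whenever}\quad\int f=0 .
\end{equation}
Let $h=\chi H/\sqrt n$. On $\spt\chi$, $|H|+|\nabla H|\le C\sqrt n$. Since $\cL H=-wH$,
\[
|\cQ(h,f)|=\frac1{\sqrt n}\Big|\int\nabla\chi\cdot(H\nabla f-f\nabla H)\Big|\le C\sqrt p\,\|f\|_{H^1},
\]
and $\cQ(h,h)=\frac1n\int H^2|\nabla\chi|^2\in[0,Cp]$. In particular, $\int|\nabla h|^2\to0$. So Lemma \ref{bigH} and the Poincar\'e inequality give $|\int h|\ge c$.

We may therefore write $\chi|A|=ah+f$ with $|a|\le C$ and $\int f=0$. By \eqref{Gap},
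\[
\cQ(\chi|A|,\chi|A|)\ge-C\sqrt p\,\|f\|_{H^1}+c\|f\|_{H^1}^2\ge-Cp .
\]
On the other hand, $\cL A=-wA$, \eqref{Kato} and Lemma \ref{good} give
\[
\cQ(\chi|A|,\chi|A|)=\int V|\nabla\chi|^2-\int\chi^2\big(|\nabla A|^2-|\nabla|A||^2\big)\le Cp-\big(\tfrac23-o(1)\big)\delta .
\]
Hence, $\delta\le Cp$. This contradicts Lemma \ref{good} and proves the theorem.
\end{proof}

\section{Flows of low entropy}
In this section we deduce the corollaries. We use the Solomon--Yau least volume theorem \cite[Theorem 1.1]{OAI}. It states that a closed, connected minimal hypersurface of $\Sp^{l+1}$, $l\ge2$, that is not totally geodesic has at least the volume of the smallest of the products $\sqrt{a/l}\,\Sp^a\times\sqrt{b/l}\,\Sp^b$ with $a+b=l$ and $a,b\ge1$. The cone over this product has density $\Lambda_a\Lambda_b/\Lambda_{a+b}$.

\begin{proof}[Proof of Corollary \ref{weak}]
By Theorem \ref{main}, it suffices to show that the varifold is a smooth hypersurface of multiplicity one. Its entropy is less than $\frac32$. Suppose it has a singular point. By Allard's theorem \cite{All} and dimension reduction, it has an iterated tangent cone $\mathcal C\times\R^{n-l-1}$, $0\le l\le n-1$, where $\mathcal C\subset\R^{l+2}$ is non-flat, and smooth of multiplicity one away from the origin. The density of $\mathcal C$ obeys \eqref{Bound}.

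If $l=0$, then $\mathcal C$ has at least three rays and density at least $\frac32$. If $l=1$, then its link is a great circle and $\mathcal C$ is flat. So $l\ge2$. The link is connected, as the density is less than $2$. Hence, the density is at least $\Lambda_a\Lambda_b/\Lambda_{a+b}$ for some $a\le b$ with $a+b<n$. If $a\le n/4$, this exceeds $\Lambda_{n/4}=\sqrt2(1+\frac1{3n}+O(n^{-2}))$. Otherwise, as $\frac1a+\frac1b-\frac1{a+b}\ge\frac3n$, \eqref{Stir} shows that it is at least $\sqrt2(1+\frac1{4n}-O(n^{-2}))$. Both contradict \eqref{Bound} for $n$ large.

The last claim follows because the time $-1$ slice of a tangent flow is an integral varifold that satisfies \eqref{SS} weakly and has at most the initial entropy \cite{H,I}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flow}]
For $n$ large, $\Lambda_{n-1}$ obeys \eqref{Bound} with $\epsilon=\frac12$. Consider a tangent flow at a singular point at the first singular time. By Corollary \ref{weak} and \cite{Wh}, it is a round cylinder of multiplicity one, with $\Lambda_k\le\lambda(M)\le\Lambda_{n-1}$. If $k=n-1$, then equality holds in the monotonicity formula, and $M$ is itself a translate and dilate of this cylinder. This is impossible, as $M$ is closed. So the tangent flow is a round sphere, and by \cite{Wh} the rescaled flows converge to it smoothly. As $M$ is connected, the whole flow disappears at this point. The level set flow agrees with the smooth flow, so it is connected and has empty interior at all times.
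\end{proof}

\end{document}
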